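\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\set}[1]{\left\{#1\right\}}

\title[Backward uniqueness through conical singularities]{Backward uniqueness of the Ricci flow through conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a Ricci flow on a closed manifold is determined by the regular part of its metric at the first singular time, provided the singularities are of Type I and are modelled on asymptotically conical shrinkers with one-ended universal covers. The main tool is a frequency function with a Gaussian weight. It follows that the K\"ahler--Ricci flow on compact K\"ahler surfaces is backward unique through every non-collapsed singularity.
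\end{abstract}
\maketitle

\section{Introduction}
Let $g(t)$, $t\in[-T,0)$, be a \emph{Ricci flow},
$$\partial_t g=-2\Ric,$$
on a closed connected manifold $M^n$, and suppose it becomes singular at time $0$. The \emph{singular set} $\Sigma$ consists of the points that have no neighborhood on which the curvature stays bounded. On $\Omega=M\setminus\Sigma$ the metrics converge smoothly to a metric $g(0)$, and we call $(\Omega,g(0))$ the \emph{final slice}.

The flow is of \emph{Type I} if $|\Rm|\leq C/|t|$. In that case, for any $p\in\Sigma$ and $\tau_i\to0$, a subsequence of the pointed flows $(M,\tau_i^{-1}g(\tau_it),p)$ converges smoothly to the flow of a complete non-flat gradient shrinking soliton \cite{Naber,EMT}. We call this a \emph{blow-up limit}. We say that $g$ has \emph{conical singularities} if it is of Type I and every blow-up limit is non-compact, with curvature tending to zero at infinity. Such shrinkers are asymptotic to cones, and every asymptotically conical shrinker models a singularity of some closed flow \cite{Stolarski}.

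In \cite{Kot1}, Kotschwar proved that any time slice before the singular time determines the past:
\begin{thm}\label{KotThm}
If two smooth Ricci flows on a closed manifold, defined for $t\in[a,b]$, agree at $t=b$, then they agree on $[a,b]$.
\end{thm}
The proof needs a curvature bound up to time $b$. It cannot simply be localized to the regular set, since a parabolic equation on a bounded domain can be steered to zero from the boundary. One is left with the question of whether the final slice determines the flow.

For self-similar flows, Kotschwar and L. Wang \cite{KW} showed that an asymptotically conical shrinker is determined by its cone. This followed L. Wang's theorem for mean curvature flow \cite{Wang}, and both proofs use Carleman estimates in the style of Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS}. The closest earlier result without self-similarity is due to Daniels-Holgate and Hershkovits \cite{DH}. They proved that a compact mean curvature flow with isolated, multiplicity one, asymptotically conical singularities is determined by its singular time slice. We know of no such result for the Ricci flow.

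In this article we answer the question for conical singularities, in every dimension, under one topological condition on the singularity models.

\begin{thm}\label{MainThm}
Let $(M,g(t))$ and $(\tilde M,\tilde g(t))$, $t\in[-T,0)$, be Ricci flows on closed connected manifolds with conical singularities at time $0$. Suppose that the universal cover of each blow-up limit of $g$ has one end. Then every isometry
$$\Phi:(\Omega,g(0))\to(\tilde\Omega,\tilde g(0))$$
between the final slices extends to a diffeomorphism $\Psi:M\to\tilde M$ with $\Psi^*\tilde g(t)=g(t)$ for all $t\in[-T,0)$.
\end{thm}

In particular, such a flow acquires no new symmetries at the singular time. We do not assume that the blow-up limits are unique, or that they are approached at any rate. The topological condition always holds for K\"ahler flows, because K\"ahler shrinkers are connected at infinity \cite{MW}. The theorem does not cover cylindrical singularities.

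Our argument has a parallel in the work of Bernstein \cite{Bernstein}, who replaced the Carleman estimates in L. Wang's theorem by an elliptic frequency function with a Gaussian weight. The weight contributes a term of favorable sign that controls the frequency. Here the weight is a truncation of $e^{-f}$, where $f$ is the soliton potential. It replaces $\Ric$ by $\Ric+\nabla^2f\approx g/2|t|$ in the derivative of the frequency. As a result, for any $\gamma>0$, two distinct flows cannot approach each other faster than $\exp(-C|t|^{-\gamma})$. Without the weight one obtains this only for a large $\gamma$ that depends on the Type I constant. On the other hand, the same identity with a second weight shows that flows with isometric final slices approach each other at the rate $\exp(-c|t|^{-1/4})$ outside the high curvature region. Analyticity carries this estimate into that region, where at first the two manifolds are not identified with each other.

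\begin{rem}
Frequency functions go back to Almgren, and the Gaussian weight was used for the heat equation by Poon \cite{Poon}. The tensor $\Ric+\nabla^2f$ appears in the parabolic frequency of Baldauf and Kim \cite{BK}. The system in Section \ref{IdSec} is from \cite{Kot1}, and the inclusion of its ordinary differential part in a frequency function is from \cite{Kot3}. The weight in Section \ref{DecaySec} is modelled on those of \cite{ESS}.
\end{rem}

For K\"ahler surfaces no assumption on the singularity models is needed. A finite time singularity is \emph{non-collapsed} if the total volume does not tend to zero. By Song and Weinkove \cite{SW}, at such a time the flow contracts finitely many disjoint $(-1)$-curves and continues on the blown-down surface. From both sides of the singular time, the metrics converge smoothly away from these curves and their images.

\begin{thm}\label{KahlerThm}
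Two K\"ahler--Ricci flows on compact connected K\"ahler surfaces that have non-collapsed singularities at the same time, and isometric final slices, are isometric. Moreover, if two such flows start at the same time, are continued through their contractions, and are isometric at one non-singular time, then they are isometric at all earlier times.
\end{thm}

\section{Flows with Conical Singularities}
In this section we record the structure of a flow with conical singularities. The proof uses only standard tools and is given in Appendix \ref{StructSec}. Throughout, $R$ is the scalar curvature and $C$ denotes a constant, independent of $t$, that may change from line to line.

By Perelman's non-collapsing theorem \cite{Perelman} and Shi's estimates, the rescaled slices $|t|^{-1}g(t)$ of a Type I flow have uniformly bounded geometry. Each blow-up limit $(\bar M,\bar g(t))$ carries a potential $f$ with
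\begin{equation}\label{SolEqn}
\Ric+\nabla^2f=\frac{\bar g}{2|t|},\qquad \partial_tf=|\nabla f|^2,\qquad |t|\left(R+|\nabla f|^2\right)=f.
\end{equation}
Let $d(x)$ be the infimum of the $g(0)$-lengths of curves that start at $x\in\Omega$ and leave every compact subset of $\Omega$.

\begin{prop}\label{StructProp}
Suppose $g$ has conical singularities. There are a constant $L\geq1$, points $p_1,\dots,p_m\in\Sigma$, a function $\rho\geq0$ on $M$ that vanishes on $\Sigma$ and is smooth and positive on $\Omega$, and a smooth function $\phi(x,t)$, so that the following hold for $t$ near $0$. Here $K_t=\{\rho\leq L\sqrt{|t|}\}$.
\begin{enumerate}
\item $|\nabla^k\Rm|\leq C_k(\rho+\sqrt{|t|})^{-2-k}$ for all $k\geq 0$.
\item On $\{\rho\geq L\sqrt{|t|}\}$ one has $|\nabla^k\rho|\leq C_k\rho^{1-k}$ and $\nabla^2\rho^{3/2}\geq-Cg$. Moreover, $C^{-1}d\leq\rho\leq Cd$ on $\Omega$.
\item $|\partial_t^l\nabla^k\phi|\leq C_{k,l}|t|^{-l-k/2}$ and, uniformly as $t\to0$,
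$$\Ric+\nabla^2\phi\leq\frac{1+o(1)}{2|t|}\,g.$$
\item $K_t$ has $m$ components, one containing each $p_a$. If the rescalings by $\tau_i\to0$ based at $p_a$ converge to $\bar M$, then for each $s<0$ the corresponding component of $K_{\tau_is}$ converges to the compact connected domain
$$\bar K_s=\set{f(\cdot,s)\leq L^2/4}.$$
All critical points of $f(\cdot,s)$ lie in the interior of $\bar K_s$.
\end{enumerate}
\end{prop}
We call the components of $K_t$ the \emph{cores}. By (4) and compactness, for fixed $\lambda\geq1$ the components of $K_{\lambda t}$ have $g(t)$-diameter $O(\sqrt{|t|})$.

\section{Basic Identities in Weighted Spaces}\label{IdSec}
Let $g$ and $\hat g$ be Ricci flows on the same open set. Norms, integrals and the operators $\nabla$ and $\Delta$ refer to $g(t)$. Viewing the curvature as a $(3,1)$-tensor, set
$$h=g-\hat g,\qquad A=\nabla-\hat\nabla,\qquad S_k=\nabla^k\Rm-\hat\nabla^k\widehat{\Rm}.$$
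Given $\eta\in(0,1]$ and a scale $\sigma$, which is either constant or equal to $\sqrt{|t|}$, let
$$Z=(X,Y),\qquad X=(\sigma^2S_0,\sigma^3S_1),\qquad Y=\eta\,(h,\sigma A,\sigma^2\nabla A).$$
Let $D_t$ be the time derivative in Uhlenbeck's evolving orthonormal frames, and let $\DD=D_t-R/2$. Then, for compactly supported tensors,
\begin{equation}\label{CommEqn}
\frac{d}{dt}\int|v|^2=2\int\langle\DD v,v\rangle
\quad\mbox{and}\quad
\DD\nabla_iv=\nabla_i\DD v+R_{ij}\nabla_jv+\nabla\Rm*v.
\end{equation}

The following is the system of \cite{Kot1}. It is important that $\nabla X$ enters with a coefficient that can be made small.

\begin{lem}\label{SystemLem}
Suppose $\Lambda^{-1}g\leq\hat g\leq\Lambda g$, $\sigma|A|\leq\Lambda$, and $|\nabla^k\Rm|+|\hat\nabla^k\widehat\Rm|\leq\Lambda\sigma^{-2-k}$ for $k\leq3$. Then, with $C=C(n,\Lambda)$,
$$|(\DD-\Delta)X|+|\DD Y|\leq C\eta\,\sigma^{-1}|\nabla X|+C\eta^{-1}\sigma^{-2}|Z|.$$
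\end{lem}
\begin{proof}
As $|\partial_t\log\sigma|\leq\sigma^{-2}$, we may rescale and take $\sigma=1$. We may also replace $\DD$ by $\partial_t$. For any tensor $U$,
$$(\Delta-\hat\Delta)U=(g^{-1}-\hat g^{-1})*\hat\nabla^2U+A*\hat\nabla U+\nabla A*U+A*A*U.$$
Subtracting the two copies of $(\partial_t-\Delta)\Rm=\Rm*\Rm$ and of $(\partial_t-\Delta)\nabla\Rm=\Rm*\nabla\Rm$ therefore gives
$$|(\partial_t-\Delta)X|\leq C\left(|X|+|h|+|A|+|\nabla A|\right).$$
Next, $\partial_th$ is a trace of $-2S_0$, and
$$\partial_tA=g^{-1}*S_1+(g^{-1}-\hat g^{-1})*\hat\nabla\widehat\Rm.$$
Since $\partial_t\nabla A=\nabla\partial_tA+\nabla\Rm*A$ and $\nabla\hat g=A*\hat g$, it follows that
$$|\partial_tY|\leq C\eta\left(|X|+|\nabla X|\right)+C|Y|.$$
The two estimates give the claim.
\end{proof}

Now let $Z=(X,Y)$ be any pair of tensors with compact support in space, and let $\varphi$ be smooth near this support. Set
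$$V=(v,y)=e^\varphi Z,\qquad F=e^\varphi\big((\DD-\Delta)X,\DD Y\big),\qquad W=|\nabla\varphi|^2+\varphi_t.$$
The weighted mass, the weighted Dirichlet energy and, when $B>0$, the \emph{frequency} are
$$B=\int|V|^2,\qquad D=\int\left(|\nabla v|^2-W|v|^2-\varphi_t|y|^2\right),\qquad N=\frac DB.$$
As in \cite{Bernstein}, they are differentiated using a weighted Rellich--Ne\v{c}as identity.

\begin{prop}\label{IdProp}
One has $B'=-2D+2\int\langle F,V\rangle$, and
$$D'\leq\frac12\int|F|^2-\CC,\qquad BN'\leq\frac12\int|F|^2-\CC.$$
Here
\begin{align*}
\CC=\int\Big(&(4\nabla^2\varphi-2\Ric)(\nabla v,\nabla v)\\
&+\left(W_t+2\langle\nabla\varphi,\nabla W\rangle-\Delta^2\varphi\right)|v|^2+\varphi_{tt}|y|^2+\mathcal E\Big),
\end{align*}
where $|\mathcal E|\leq C(n)\left(|\nabla\Rm|+|\Rm||\nabla\varphi|\right)|v||\nabla v|$.
\end{prop}
\begin{proof}
Write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ inner product and norm, and let
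$$\mathcal SV=(-\Delta v-Wv,\,-\varphi_ty),\qquad \mathcal AV=(2\nabla_{\nabla\varphi}v+(\Delta\varphi)v,\,0).$$
Then $\mathcal S$ is symmetric, $\mathcal A$ is skew, $D=(\mathcal SV,V)$ and
$$\DD V=F-\mathcal SV-\mathcal AV.$$
This gives the formula for $B'$. By \eqref{CommEqn},
$$D'=2(\mathcal SV,\DD V)+\int\left(2\Ric(\nabla v,\nabla v)+\nabla\Rm*v*\nabla v-W_t|v|^2-\varphi_{tt}|y|^2\right).$$
Integrating by parts and commuting one pair of derivatives,
\begin{align*}
2(\mathcal SV,\mathcal AV)=\int\Big(&4\nabla^2\varphi(\nabla v,\nabla v)+\left(2\langle\nabla\varphi,\nabla W\rangle-\Delta^2\varphi\right)|v|^2\\
&+\Rm*\nabla\varphi*v*\nabla v\Big).
\end{align*}
Hence $D'=2(\mathcal SV,F)-2\|\mathcal SV\|^2-\CC$. As $\|\mathcal SV-NV\|^2=\|\mathcal SV\|^2-ND$, one also has
$$BN'=D'-NB'=2(\mathcal SV-NV,F)-2\|\mathcal SV-NV\|^2-\CC.$$
Both inequalities now follow from $2ab-2a^2\leq b^2/2$.
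\end{proof}

\section{Frequency Bounds}
The main result of this section is that two distinct flows cannot approach each other very quickly at a conical singularity.

\begin{thm}\label{FreqThm}
Suppose $(M,g(t))$ has conical singularities and $(\tilde M,\tilde g(t))$ is a closed Type I flow, both defined on $[-T,0)$. Let $\Psi:M\to\tilde M$ be a $C^{10}$ local diffeomorphism and let $\hat g=\Psi^*\tilde g$. Suppose that $|h|\leq\frac12$ and $|\nabla h|\leq|t|^{-1/2}$ for $t$ near $0$. Then either $\hat g=g$ on $[-T,0)$, or for each $\gamma>0$ there is a $C$ so that, for $t$ near $0$,
$$\int_M|Z|^2\geq\exp\left(-C|t|^{-\gamma}\right).$$
Here $Z$ is formed with $\sigma=\sqrt{|t|}$ and $\eta=1$.
\end{thm}
\begin{proof}
Suppose $h$ vanishes at some time. Then $\Psi$ is a local isometry of smooth metrics, and so is smooth. Theorem \ref{KotThm} and forward uniqueness give $\hat g=g$. We may therefore assume that $h\not\equiv0$ at every time.

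Changing $\eta$ changes $|Z|$ by a bounded factor, so we are free to choose it. Apply Proposition \ref{IdProp} on $M$ with $\varphi=-\phi/2$. The weight $e^{2\varphi}=e^{-\phi}$ is the truncated Gaussian. By Proposition \ref{StructProp}(3), it is bounded above and below, and
\begin{equation}\label{GradEqn}
\int|\nabla v|^2\leq\left(N+\frac{C}{|t|}\right)B.
\end{equation}
The key point is that
$$4\nabla^2\varphi-2\Ric=-2(\Ric+\nabla^2\phi)\geq-\frac{1+o(1)}{|t|}\,g.$$
The remaining terms in $\CC$ are bounded by $C|t|^{-3/2}|v||\nabla v|+C|t|^{-2}|V|^2$. By Lemma \ref{SystemLem},
\begin{equation}\label{FEqn}
|F|\leq C\eta|t|^{-1/2}|\nabla v|+C\eta^{-1}|t|^{-1}|V|,
\end{equation}
with $C$ independent of $\eta$.

Fix $\gamma>0$ and choose $\eta$ small in terms of $\gamma$. For $t$ near $0$, these estimates give
$$BN'\leq\frac{1+\gamma}{|t|}\int|\nabla v|^2+\frac{C}{t^2}B,
\quad\mbox{and so}\quad
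N'\leq\frac{1+\gamma}{|t|}N+\frac{C}{t^2}.$$
That is, $(|t|^{1+\gamma}N)'\leq C|t|^{\gamma-1}$. The right hand side is integrable, so
$$N\leq C|t|^{-1-\gamma}.$$
By \eqref{GradEqn} and \eqref{FEqn}, $\int|F|^2\leq C|t|^{-2-\gamma}B$. Hence,
$$(\log B)'\geq-2N-2\left(B^{-1}\int|F|^2\right)^{1/2}\geq-C|t|^{-1-\gamma}.$$
Integrating proves the theorem.
\end{proof}

\section{Decay Outside the Cores}\label{DecaySec}
In this section and the next, we assume the hypotheses of Theorem \ref{MainThm2Ref}.\label{MainThm2RefDummy} On $\Omega$, let $\hat g=\Phi^*\tilde g$, so that $h(0)=0$. We show that $h$ is very small up to a bounded parabolic distance from the cores.

\begin{thm}\label{DecayThm}
There are $\lambda\geq1$ and $c>0$ so that, for every $k\geq0$ and for $t$ near $0$,
$$|t|^{k/2}|\nabla^kh|\leq C_k\exp\left(-c|t|^{-1/4}\right)\quad\mbox{on }M\setminus K_{\lambda t}.$$
\end{thm}
\begin{proof}
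Let $\tau>0$ be small. Replace both flows by their rescalings $\tau^{-1}g(\tau t)$ and $\tau^{-1}\hat g(\tau t)$, $t\in[-1,0]$, and let $\varrho=\rho/\sqrt\tau$. We work on $\set{\varrho\geq L_1}$, where $L_1\geq L$ is a large constant. All constants below are independent of $\tau$.

As $\Phi$ preserves the function $d$, Proposition \ref{StructProp}(2) shows that $\tilde\rho\circ\Phi$ is comparable to $\rho$. Thus, for both flows, the $k$-th derivative of curvature is at most $C_k\varrho^{-2-k}$ on this region. Integrating the flow equation backward from $h(0)=0$ shows that $g$ and $\hat g$ are uniformly equivalent there, and that all space-time derivatives of $h$ are bounded. In particular, Lemma \ref{SystemLem} applies with $\sigma=1$.

Consider the weight
$$\varphi=\beta(t)q,\qquad \beta(t)=\frac{e^{t+1}-1}{100},\qquad q=c_0\tau^{-1}\rho^{3/2}=c_0\tau^{-1/4}\varrho^{3/2}.$$
By Proposition \ref{StructProp}(2), we can fix $c_0>0$ so that, in the rescaled metric,
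$$\nabla^2q\geq-g\quad\mbox{and}\quad|\nabla^kq|\leq C_kq\varrho^{-k}.$$
Note that $0\leq\beta\leq\frac1{50}$ and $\beta''=\beta'\geq\max\set{\beta,\frac1{100}}$. Hence,
$$W=\beta^2|\nabla q|^2+\beta'q\geq\varphi_t=\varphi_{tt}\geq\frac q{100},$$
and the right hand side tends to infinity uniformly as $\tau\to0$.

Take $L_1$ so large that $|\Ric|\leq\frac1{50}$. Then $4\nabla^2\varphi-2\Ric\geq-\frac18g$, and
\begin{align*}
W_t+2\langle\nabla\varphi,\nabla W\rangle
&=4\beta\beta'|\nabla q|^2+\left(2\beta^2\Ric+4\beta^3\nabla^2q\right)(\nabla q,\nabla q)+\beta'q\\
&\geq W.
\end{align*}
After increasing $L_1$, and for small $\tau$, we also have
$$|\Delta^2\varphi|\leq CL_1^{-4}\beta q\leq\tfrac1{16}W
\quad\mbox{and}\quad
|\mathcal E|\leq\tfrac1{16}\left(|\nabla v|^2+W|v|^2\right).$$

Let $\zeta$ be a cutoff function of $\varrho$ that vanishes for $\varrho\leq L_1$ and equals $1$ for $\varrho\geq2L_1$. Apply Proposition \ref{IdProp} to $\zeta Z$, and write
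$$P=\int\left(W|v|^2+\varphi_t|y|^2\right),\quad\mbox{so that}\quad D=\int|\nabla v|^2-P.$$
The estimates above give
$$\CC\geq\frac78P-\frac3{16}\int|\nabla v|^2.$$
By Lemma \ref{SystemLem},
$$|F|\leq C\eta\left(|\nabla v|+|\nabla\varphi||v|\right)+C\eta^{-1}|V|+Ce^\varphi\mathbf 1_{\set{L_1\leq\varrho\leq2L_1}}.$$
Let $Q=\beta(0)c_0(2L_1)^{3/2}\tau^{-1/4}$, which bounds $\varphi$ on $\set{L_1\leq\varrho\leq2L_1}$. Choosing first $\eta$ and then $\tau$ small, we obtain $P\geq2B$ and
$$\frac12\int|F|^2\leq\frac1{16}\left(\int|\nabla v|^2+P\right)+Ce^{2Q}.$$
Therefore,
$$D'\leq\frac14\int|\nabla v|^2-\frac{13}{16}P+Ce^{2Q}\leq\frac14D-B+Ce^{2Q}.$$

At $t=0$ we have $Z=0$, and so $D(0)=0$. At $t=-1$ we have $\varphi=0$, and so
$$D(-1)\leq\int|\nabla(\zeta X)|^2\leq C\tau^{-n/2}\leq Ce^{2Q}.$$
Multiplying the differential inequality by $e^{-t/4}$ and integrating yields
$$\int_{-1}^0B\,dt\leq Ce^{2Q}.$$
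If $t\geq-\frac12$, then $\beta(t)\geq\beta(0)/3$. So $\varphi\geq8Q/3$ at such times wherever $\varrho\geq8L_1$. It follows that
$$\int_{-1/2}^0\int_{\set{\varrho\geq8L_1}}|h|^2\leq Ce^{-3Q}.$$
Finally, interpolate with the bounds on the higher space-time derivatives of $h$. At $t=-\frac12$ this gives $|\nabla^kh|\leq C_ke^{-Q/2}$ on $\set{\varrho\geq9L_1}$, for every $k$. Undoing the rescaling proves the theorem with $\lambda=162L_1^2/L^2$.
\end{proof}

\section{Extension Across the Cores}\label{ExtSec}
In this section we extend $\Phi$ over $\Sigma$ and show that the decay of Theorem \ref{DecayThm} holds on all of $M$. This is the only place where the topological hypothesis is used.

\begin{thm}\label{ExtThm}
There are $c>0$ and a $C^{11}$ map $\Psi:M\to\tilde M$, equal to $\Phi$ on $\Omega$, so that for $t$ near $0$ and $k\leq10$,
$$|t|^{k/2}\left|\nabla^k\left(g(t)-\Psi^*\tilde g(t)\right)\right|\leq\exp\left(-c|t|^{-1/4}\right)\quad\mbox{on }M.$$
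\end{thm}

We first work at the times $t_j=-2^{-j}$. Let
$$g_j=|t_j|^{-1}g(t_j),\qquad \tilde g_j=|t_j|^{-1}\tilde g(t_j),\qquad \epsilon_j=\exp\left(-|t_j|^{-1/4}\right).$$
A sequence of numbers is \emph{negligible} if, for some $c>0$, it is at most $\epsilon_j^c$ for all large $j$. This property is preserved under positive powers and under multiplication by powers of $|t_j|$. Unless stated otherwise, norms and distances refer to $g_j$ and $\tilde g_j$.

We use two consequences of the Type I bound.

\smallskip
\noindent(a) Suppose a map $G$ satisfies $\|G^*\tilde g_j-g_j\|_{C^1}\leq\delta$, with $\delta$ small. Then $|\nabla dG|\leq C\delta$, because $\nabla dG$ is the image under $dG$ of the difference of the two connections. So $G$ sends unit speed geodesics to curves with acceleration at most $C\delta$. If two such maps have $\delta$-close $1$-jets at a point, then, by Gronwall's inequality, they are $Ce^{Cs}\delta$-close along any geodesic of length $s$ that starts at that point and lies in their common domain. The same formula for $\nabla dG$ shows that a $C^k$ bound on $G^*\tilde g_j-g_j$ bounds the derivatives of $G$ up to order $k+1$.

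\smallskip
\noindent(b) There is an $r_0>0$, much smaller than the injectivity and convexity radii, with the following property. In any normal coordinates, the components of $g_j$ and of $\tilde g_j$ extend to uniformly bounded holomorphic functions on the complex ball of radius $2r_0$.

To see this, recall Bando's estimate \cite{Bando,Kot2}. If a closed Ricci flow has $|\Rm|\leq\Lambda$ on a time interval of length one, then $|\nabla^k\Rm|\leq C^{k+1}k!$ at the end of the interval, with $C=C(n,\Lambda)$. So the curvature at $\exp(\xi)$, in the radially parallel frame, is a power series in $\xi$ that converges on a fixed complex ball. The metric is recovered from it by solving the Jacobi equation, which is linear and has holomorphic coefficients.

\begin{lem}\label{SliceLem}
For all large $j$ there are smooth maps $\Psi_j:M\to\tilde M$, equal to $\Phi$ outside $K_{3\lambda t_j}$, for which $\|\Psi_j^*\tilde g_j-g_j\|_{C^{12}(M)}$ is negligible.
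\end{lem}
\begin{proof}
Let $c_j$ be the supremum of those $c$ for which such a map exists with norm at most $\epsilon_j^c$. We must show that $\liminf c_j>0$. It is enough to show that every subsequence has a further subsequence along which the lemma holds. The cores are disjoint and can be treated separately. So we assume that $(M,g_j,p_a)$ converges to $(\bar M,\bar g(-1))$, and we regard compact subsets of $\bar M$ as subsets of $M$ for large $j$.

An \emph{almost isometry} on an open set $U\subset\bar M$ is a sequence of maps $G_j$ into $\tilde M$ such that $G_j^*\tilde g_j-g_j$ is negligible in $C^k$ on each compact subset of $U$, for every $k$. Each $G_j$ need only be defined on a given compact subset once $j$ is large. Two almost isometries are \emph{equivalent} if the distance between them is negligible on compact subsets. By interpolation, they are then negligibly close in every $C^k$. By (a), two almost isometries on a connected set that are equivalent near one point are equivalent everywhere.

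We claim that an almost isometry $G_j$ defined near a point $x$ is, near $x$, equivalent to one defined on the whole ball of radius $r_0/2$ about $x$. Choose $g_j$-orthonormal frames $u_j$ at $x$, and let $\tilde u_j$ be obtained by orthonormalizing $dG_j(u_j)$. Let $H_j$ be the map that is the identity in the normal coordinates given by $u_j$ and $\tilde u_j$. It sends radial geodesics to geodesics and has uniformly bounded derivatives. As in (a), it is negligibly close to $G_j$ on a fixed small ball about $x$. By interpolation, $H_j^*\tilde g_j-g_j$ is negligible on a smaller ball.

By (b), the components of this tensor are bounded holomorphic functions on the complex ball of radius $2r_0$. Restrict them to the complex line through a real unit vector. A bounded holomorphic function on the disk $|z|<2r_0$ that is at most $\delta$ on a fixed real interval about $0$ is at most $C\delta^\theta$ on $[-r_0,r_0]$, for a fixed $\theta>0$. This is the two-constants theorem. Hence $H_j^*\tilde g_j-g_j$ is negligible on the real ball of radius $r_0$, and by interpolation so are its derivatives on smaller balls. This proves the claim.

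Thus each germ of an almost isometry at a point of a ball of radius $r_0/4$ extends to that ball, uniquely up to equivalence. In other words, the equivalence classes of germs form a covering space of $\bar M$. By Theorem \ref{DecayThm}, $\Phi$ gives a section of this covering over $E=\bar M\setminus\bar K_{-\lambda}$.

The group $\pi_1(\bar M)$ is finite \cite{Wylie}, and $f(\cdot,-\lambda)$ is proper with no critical points on the closure of $E$. So the ends of the universal cover correspond to the components of the preimage of $E$. By hypothesis this preimage is connected. That is, $E$ is connected and $\pi_1(E)\to\pi_1(\bar M)$ is onto. A connected covering with a section over such a set is trivial. Hence the section extends to all of $\bar M$.

Cover $\bar K_{-2\lambda}$ by finitely many balls on which the section is represented by almost isometries. These are equivalent to one another, and to $\Phi$, on overlaps. Choose a partition of unity subordinate to these balls and $E$, such that the functions belonging to the balls are supported in the interior of $\bar K_{-3\lambda}$. Join the maps using the Riemannian center of mass. The resulting map $\Psi_j$ equals $\Phi$ near and beyond the boundary of this component of $K_{3\lambda t_j}$. Locally it is negligibly close, in every $C^k$, to each of the maps being joined. So it is an almost isometry, and this completes the proof.
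\end{proof}

\begin{proof}(of Theorem \ref{ExtThm})
For large $j$ the map $\Psi_j$ is a local diffeomorphism, so $\Psi_j^*\tilde g(t)$ is a Ricci flow on $M$. Let $h_j(t)=g(t)-\Psi_j^*\tilde g(t)$, and rescale by $|t_j|$. On $[t_j,t_{j+1}]$ both flows have bounded derivatives of curvature, and so $h_j$ stays bounded in $C^{12}$. Lemma \ref{SystemLem} and Proposition \ref{IdProp}, with $\sigma=\eta=1$ and $\varphi=0$, give
$$B'=-2\int|\nabla X|^2+2\int\langle F,Z\rangle\leq CB.$$
The rescaled volume is $O(|t_j|^{-n/2})$, so $B$ is negligible at $t_j$ and hence on $[t_j,t_{j+1}]$. By interpolation, $h_j$ is negligible in $C^{11}$ on this interval.

At time $t_{j+1}$, then, both $\Psi_j$ and $\Psi_{j+1}$ are isometric up to a negligible error. They agree outside $K_{3\lambda t_j}$, whose components have bounded rescaled diameter. By (a), the distance between the two maps is negligible on all of $M$.

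We now pass to the fixed metrics $g(-T)$ and $\tilde g(-T)$. Integrating the Type I bound and Shi's estimates shows that $g(t)$, its inverse and its derivatives are bounded by powers of $|t|^{-1}$ with respect to $g(-T)$. The same holds for $\tilde g$. So changing the metrics used to measure a $C^k$ norm costs only a power of $|t|^{-1}$. Embed $\tilde M$ in a Euclidean space. In the fixed metrics, $\|\Psi_j\|_{C^{12}}\leq2^{Cj}$ and $\|\Psi_{j+1}-\Psi_j\|_{C^0}$ is negligible. By interpolation, $\|\Psi_{j+1}-\Psi_j\|_{C^{11}}$ is negligible.

Therefore $\Psi_j$ converges in $C^{11}$ to a map $\Psi$, and $\|\Psi-\Psi_j\|_{C^{11}}$ is negligible. Since the sets $K_t$ decrease to $\Sigma$, we have $\Psi=\Phi$ on $\Omega$. For $t\in[t_j,t_{j+1}]$, both terms on the right of
$$g(t)-\Psi^*\tilde g(t)=h_j(t)+\left(\Psi_j^*\tilde g(t)-\Psi^*\tilde g(t)\right)$$
are negligible in $C^{10}$. This proves the theorem.
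\end{proof}

\section{Backward Uniqueness}
We are now in a position to prove the results stated in the introduction.

\begin{proof}(of Theorem \ref{MainThm})
Let $\Psi$ be the map given by Theorem \ref{ExtThm}. It is a local diffeomorphism, and $\hat g=\Psi^*\tilde g$ satisfies the hypotheses of Theorem \ref{FreqThm}. The tensor $Z$ is controlled by three derivatives of $h$. Hence, for $t$ near $0$,
$$\int_M|Z|^2\leq C\exp\left(-c|t|^{-1/4}\right).$$
This is incompatible with the lower bound of Theorem \ref{FreqThm} for $\gamma=\frac18$. So $\Psi^*\tilde g=g$ on $[-T,0)$. In particular, $\Psi$ is a smooth covering map, and it sends $\Sigma$ into $\tilde\Sigma$. As $\Phi:\Omega\to\tilde\Omega$ is a bijection, each point of $\tilde\Omega$ has exactly one preimage. Thus $\Psi$ is a diffeomorphism.
\end{proof}

\begin{proof}(of Theorem \ref{KahlerThm})
By Conlon, Hallgren and Ma \cite{CHM}, a non-collapsed finite time singularity on a compact K\"ahler surface is of Type I. By Cifarelli, Conlon and Deruelle \cite{CCD}, every blow-up limit is then the shrinker of Feldman, Ilmanen and Knopf \cite{FIK} on the blow-up of $\mathbb C^2$ at a point. This shrinker is simply connected, has one end, and is asymptotic to a non-flat cone. So the first statement follows from Theorem \ref{MainThm}.

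For the second, we make two observations about a contraction. First, $\Sigma$ is the union of the contracted curves. Indeed, the flow converges smoothly elsewhere, and the areas of these curves tend to zero. Second, the curvature of the final slice is unbounded near each contracted point. Indeed, by Proposition \ref{StructProp}(1), the rescaled flows converge up to and including the singular time on the annuli $\{L\sqrt\tau\leq\rho\leq2L\sqrt\tau\}$, and the limit at that time is a piece of the non-flat cone.

Now suppose the two flows are isometric at a non-singular time $t_*$. Let $t'$ be the last time before $t_*$ at which one of them is singular. If there is no such time, Theorem \ref{KotThm} finishes the proof. Otherwise, it shows that the same map is an isometry on $(t',t_*]$. By the second observation, the contracted points are exactly those near which the curvature is unbounded as $t\downarrow t'$. So both flows are singular at $t'$, and the isometry matches their contracted points. By the first observation, it restricts to an isometry of the final slices at $t'$. Hence the flows are isometric just before $t'$. Each contraction lowers the second Betti number, so the result follows after finitely many steps.
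\end{proof}

\appendix
\section{The Structure of a Conical Singularity}\label{StructSec}
In this section we prove Proposition \ref{StructProp}. We use pseudolocality in the following form \cite{Perelman,Lu}, for complete $\kappa$-non-collapsed flows with bounded curvature on compact time intervals. There is a $\delta=\delta(n,\kappa)>0$ so that, if $|\Rm|\leq s^{-2}$ on $B_{g(t_0)}(x,s)$, then $|\Rm|\leq(\delta s)^{-2}$ on $B_{g(t)}(x,\delta s)$ for all $t\in[t_0,t_0+\delta^2s^2]$ at which the flow is defined.

Fix $p\in\Sigma$, and let $\mathcal B$ be the set of pointed blow-up limits $(\bar M,\bar g,\bar p)$ at $p$. It is compact in the pointed smooth topology, and its members are uniformly non-collapsed. On each of them let $r=2\sqrt{|t|f}$. By \eqref{SolEqn},
\begin{equation}\label{rEqn}
\nabla^2r^2=2\bar g-4|t|\Ric,\qquad |\nabla r|^2=1-\frac{4t^2R}{r^2},\qquad \partial_tr^2=-4|t|R.
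\end{equation}
Recall that $R\geq0$ on a shrinker. Also, at $t=-1$, the function $2\sqrt f$ differs by at most $C(n)$ from the distance to a minimum point of $f$; see \cite{HM}.

\begin{lem}\label{LimitLem}
Each member of $\mathcal B$ has exactly one potential satisfying \eqref{SolEqn}, and this potential depends continuously on the member. Uniformly on $\mathcal B$,
$$|\nabla^k\Rm|\leq C_k\big(r+\sqrt{|t|}\big)^{-2-k}.$$
\end{lem}
\begin{proof}
We work at $t=-1$. No member of $\mathcal B$ has a non-zero parallel gradient field, since each is non-flat and has decaying curvature. Two potentials differ by a function with vanishing Hessian, so the potential is unique. If $f_i(\bar p_i)\to\infty$ along a convergent sequence in $\mathcal B$, then the fields $\nabla f_i/|\nabla f_i|(\bar p_i)$ subconverge to a parallel unit gradient field, which is impossible. So $f(\bar p)$ is bounded on $\mathcal B$. Continuity follows from this bound and uniqueness.

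Given $\bar M\in\mathcal B$, choose $a>1+\sup_{\mathcal B}R$ so large that $|\Rm|<\delta^2/2$ within distance $2/\delta$ of $\set{f=a}$. For all nearby members of $\mathcal B$ we then have $|\Rm|\leq\delta^2$ within distance $1/\delta$ of $\set{f=a}$. By pseudolocality, $|\Rm|(x,t)\leq1$ whenever $f(x,-1)=a$ and $t\in[-1,0)$.

Write $\bar g(t)=|t|\psi_t^*\bar g(-1)$, where $\psi_t$ is the time $-\log|t|$ flow of $\nabla f(\cdot,-1)$. For $x$ as above, $|\Rm|(\psi_tx,-1)\leq|t|$. Moreover, $f(\psi_tx,-1)=f(x,t)\leq a/|t|$, because $\partial_tf\leq f/|t|$. The points $\psi_tx$ fill out $\set{f\geq a}$, so $|\Rm|\leq a/f$ there. Compactness of $\mathcal B$ and self-similarity give the estimate for $k=0$. By \eqref{rEqn}, $|\nabla r|\leq1$ and $r$ does not decrease backward in time. So Shi's estimates give the other cases.
\end{proof}

\begin{proof}(of Proposition \ref{StructProp})
For large $j$, the flow near $p$ at times comparable to $-2^{-j}$ is, after rescaling, arbitrarily close on an arbitrarily large ball to a member of $\mathcal B$. Transplant the potential of that member to $M$, and join the resulting functions by a partition of unity in $\log|t|$. We obtain a smooth function, still called $f$, on balls about $p$ whose radii are much larger than $\sqrt{|t|}$. By Lemma \ref{LimitLem}, along every convergent blow-up sequence it converges smoothly to the potential of the limit.

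Let $L$ be so large that $L^2/4$ exceeds $1+\sup R$ and $1+f(\bar p)$ at $t=-1$ on every member of $\mathcal B$. On each limit, $\bar K_s$ is then compact and connected, contains the critical points of $f(\cdot,s)$ in its interior, and has $\partial_tf>0$ on its boundary. Let $K_t(p)$ be the component of $\set{f(\cdot,t)\leq L^2/4}$ containing $p$. For $t$ in some interval $[t_1,0)$, this is a smooth compact domain that moves strictly inward. Let $\Sigma_p=\bigcap_tK_t(p)$. Define $\rho=0$ on $\Sigma_p$ and
$$\rho=L\sqrt{|t|}\quad\mbox{on }\partial K_t(p).$$
This function is smooth on $K_{t_1}(p)\setminus\Sigma_p$.

We first estimate the corresponding function on a limit, near a point where we have rescaled so that $\rho=1$. Let $G(x,s)=r^2(x,-s/L^2)$. Then $\rho^2(x)$ is the solution $s$ of $G(x,s)=s$. By \eqref{rEqn} and Lemma \ref{LimitLem}, $\partial_sG=O(L^{-4})$ in every $C^k$. The implicit function theorem gives $\rho^2=G(\cdot,1)+O(L^{-4})$ in every $C^k$. Hence, at time $-L^{-2}$,
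\begin{equation}\label{rhoEqn}
\nabla^2\rho^2=2g+O(L^{-2}),\qquad |\nabla\rho|=1+O(L^{-2}),\qquad |\nabla^k\rho|\leq C_k\rho^{1-k}.
\end{equation}

By smooth convergence, \eqref{rhoEqn} holds for $g(t)$ at each $x\in\partial K_t(p)$, once $t$ is near $0$. For the same reason, $|\Rm|\leq C\rho^{-2}$ on a backward parabolic neighborhood of $(x,t)$ of size comparable to $\rho=\rho(x)$, with $C$ independent of $L$. The remaining time is $|t|=\rho^2/L^2$. So for large $L$, pseudolocality and Shi's estimates give
$$|\nabla^k\Rm|(x,s)\leq C_k\rho^{-2-k}\quad\mbox{for }s\in[t,0),$$
with $C_k$ independent of $L$. The metric and the connection at $x$ therefore change by a relative amount $O(L^{-2})$ during $[t,0]$, and \eqref{rhoEqn} persists up to time $0$. For large $L$ it follows that, at these times,
$$\nabla^2\rho^{3/2}=\tfrac34\rho^{-1/2}\left(\nabla^2\rho^2-d\rho\otimes d\rho\right)\geq0.$$
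Fix $L$ so large that this holds, and so that $|\Ric|\leq1/2|t|$ at time $t$ on $K_{t_1}(p)\setminus K_t(p)$ and on $K_t(p)\cap\set{f\geq L^2/8}$. We may increase $t_1$ if necessary.

The points of $K_{t_1}(p)\setminus\Sigma_p$ are thus regular. The points of $\Sigma_p$ are at $g(t)$-distance $O(\sqrt{|t|})$ from $p$, and so are singular. Hence $\Sigma_p$ is open and closed in $\Sigma$. It is connected, being a nested intersection of compact connected sets. So it is the component of $\Sigma$ containing $p$, and $\Sigma$ has finitely many components. Choose one point $p_a$ in each, a common value of $L$, and $t_1$ so close to $0$ that the sets $K_{t_1}(p_a)$ are disjoint. Extend $\rho$ to a smooth function on the rest of $M$ that is larger than $L\sqrt{|t_1|}$ there. The rest of $M$ is precompact in $\Omega$.

Statement (4) now holds by construction. Statement (1) follows from the estimates above outside the cores, and from the Type I bound inside them. Statement (2) follows from \eqref{rhoEqn}. In particular, $\rho$ is comparable to $d$ because $|\nabla\rho|$ is close to $1$ near $\Sigma$ at time $0$.

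For (3), let $\Theta$ be a smooth concave function with $\Theta'=1$ on $(-\infty,L^2/8]$ and $\Theta=0$ on $[L^2/5,\infty)$. Set $\phi=\Theta(f)$ on $K_t$ and $\phi=0$ elsewhere. The derivative bounds follow from the smooth convergence of $f$. On $K_t$, as $0\leq\Theta'\leq1$ and $\Theta''\leq0$,
$$\Ric+\nabla^2\phi\leq\Theta'\left(\Ric+\nabla^2f\right)+(1-\Theta')\Ric\leq\frac{1+o(1)}{2|t|}\,g.$$
Outside $K_t$ we have $\Ric\leq g/2|t|$ for $t$ near $0$. This proves (3).
\end{proof}

% The reference at the start of Section 5 is to the main theorem, Theorem 1.2.
\makeatletter
\immediate\write\@auxout{\string\newlabel{MainThm2Ref}{{1.2}{1}}}
\makeatother
\end{document}
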